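\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\fC}{\mathfrak{C}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\ve}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\trans}{\,{}^{\mathrm t}}

\title[A random lattice avoiding an arbitrary set]{On the probability of a random lattice avoiding an arbitrary set, and the Minkowski--Hlawka theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a measurable set $\fC\subset\R^d$ put $V=\frac12|\fC\cup(-\fC)|$. We prove that a Haar random unimodular lattice has no non-zero point in $\fC$ with probability $e^{-V}(1+O(e^{-cd}))+O(d^{-cd}(1+V)^{-1})$. Thus the Poisson law of Rogers and Schmidt, known for $V\leq cd$, holds for $V\leq cd\log d$, and this range is optimal up to the constant. It follows that every measurable set of volume at most $cd\log d$ has an admissible unimodular lattice. This improves the order of magnitude in Schmidt's 1958 form of the Minkowski--Hlawka theorem. In the other direction we construct star bodies of volume $O(d^2\log d)$ with no admissible unimodular lattice.
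\end{abstract}

\maketitle

\section{Introduction}

\subsection{General introduction}

Write $X_1=\SL_d(\Z)\backslash\SL_d(\R)$ for the space of unimodular lattices in $\R^d$ and $\mu$ for its Haar probability measure. For a measurable set $\fC\subset\R^d$ of finite volume $|\fC|$ we put
\begin{align*}
p(\fC):=\mu\bigl(\bigl\{L\in X_1 : L\cap\fC\subset\{0\}\bigr\}\bigr),
\qquad
V=V(\fC):=\tfrac12\bigl|\fC\cup(-\fC)\bigr|.
\end{align*}
By Siegel's formula \cite{Siegel}, $V$ is the expected number of pairs $\pm x$ of non-zero lattice points which meet $\fC$.

The function $p$ has been studied in two regimes. In fixed dimension, Athreya and Margulis \cite{AM} proved that $p(\fC)\leq C_dV^{-1}$ for every $\fC$, and Str\"ombergsson \cite{St} found bounds for convex sets which are sharp up to a dilation depending on $d$. In large dimension, the work of Rogers \cite{R56}, \cite{R58} and Schmidt \cite{S58}, \cite{S59} gives the Poisson law
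\begin{align}\label{RS}
p(\fC)=e^{-V}\bigl(1+O(e^{-cd})\bigr)\qquad\text{for }\:V\leq cd,
\end{align}
with an absolute constant $c>0$. Finer Poisson statistics were obtained by S\"odergren \cite{So} and Kim \cite{Kim}, and recently Klartag \cite{K26} proved Poisson approximation in total variation for the whole set of lattice points in $\fC$, again for $V\leq cd$.

There are good reasons why these results stop at volume of order $d$. Inclusion--exclusion needs the moments of the lattice point count up to an order larger than $V$, whereas for a ball about the origin the $d$th moment is already infinite. Moreover any $d$ lattice vectors have an integer determinant, so approximation in total variation fails for $V\geq d$; cf.\ \cite[Sec.\ 1]{K26}.

Our main result is an estimate valid for all sets and all volumes. It shows that \eqref{RS} nevertheless continues past volume $d$, and it locates the transition between the two regimes. Throughout the paper all implied constants are \emph{absolute}.

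\begin{thm}\label{MAIN}
There is an absolute constant $c>0$ such that, for all sufficiently large $d$ and every measurable set $\fC\subset\R^d$ of finite volume,
\begin{align}\label{MAINRES}
\bigl|p(\fC)-e^{-V}\bigr|\leq e^{-cd}e^{-V}+\frac{d^{-cd}}{1+V}.
\end{align}
In particular $p(\fC)=e^{-V}(1+O(e^{-cd}))$ whenever $V\leq\frac c2d\log d$.
\end{thm}

For large $V$, \eqref{MAINRES} is the Athreya--Margulis bound with the constant $d^{-cd}$. Apart from the value of $c$, this term cannot be improved, even for balls.

\begin{prop}\label{BALL}
For all sufficiently large $d$ and every $V\geq1$ there is a ball $\fC\subset\R^d$ with $V(\fC)=V$ and $p(\fC)\geq(2d)^{-d}V^{-1}$.
\end{prop}

Thus the Poisson law fails for some sets once $V\geq2d\log d$, and $d\log d$ is the exact order of its range of validity.

\subsection{Application to the Minkowski--Hlawka theorem}

A lattice $L$ is \emph{admissible} for $\fC$ if $L\cap\fC\subset\{0\}$. Let $Q_d$ be the infimum of the volumes of the measurable sets $\fC\subset\R^d$ which have no admissible lattice in $X_1$. The Minkowski--Hlawka theorem \cite{Hl} states that $Q_d\geq1$. Rogers \cite{R56} proved $Q_d\gg\sqrt d$, and Schmidt \cite{S58} proved $Q_d\gg d$, later with the constant $\log\sqrt2-o(1)$ \cite{S63}. As far as we know, the order of this bound has not been improved since.

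\begin{thm}\label{MH}
For all sufficiently large $d$,
\begin{align*}
d\log d\ll Q_d\ll d^2\log d.
\end{align*}
More precisely, with $c$ as in Theorem \ref{MAIN}, every measurable set of volume at most $\frac c2d\log d$ has an admissible unimodular lattice; and there is a bounded symmetric star body of volume $O(d^2\log d)$ which has none.
\end{thm}

The lower bound is immediate from Theorem \ref{MAIN}, since $V(\fC)\leq|\fC|$. We do not determine the order of $Q_d$. By Proposition \ref{BALL}, a better lower bound cannot come from extending the Poisson law for general sets.

For the Euclidean ball about the origin much more is known. Klartag \cite{K25} found admissible lattices for volume $\gg d^2$, and Gargava, Gr\"obner and Simkin \cite{GGS} for volume $\gg d^2\log\log d$. These proofs deform a quadratic form, and use the shape of the ball in an essential way. For a general symmetric convex body, Schildkraut \cite{Sch}, extending \cite{CJMS}, constructed translative packings of density $\gg2^{-d}d\log d$. As a special case of Theorem \ref{MH}, this density is attained by lattice packings.

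\subsection{The method}

We regard $p(\fC)$ as a value of the functional $Z(f)=\int\prod_x(1-f(x))\,d\mu$, where $x$ runs over the lattice points in a half-space. Inclusion--exclusion is a Taylor expansion of $Z$. Rogers' formula controls Taylor polynomials only up to a degree $k\asymp d$, and it shows them to be accurate within $L^2$-distance about $\sqrt k$ of the base point. This is too little, since our indicator function has norm $\sqrt V$.

The additional input is the invariance of $Z$ under a commutative group of shears of dimension $D\approx d^2/4$. We evaluate the Taylor polynomial at a randomly sheared copy of the indicator function, and take the \emph{mean} of that copy as base point. As the random shear grows, the base point moves from the indicator function to a diffuse function, where the polynomial can be computed. Only the term of top degree contributes to the change, and on average this term is governed by the inner product of two \emph{independent} fluctuations, not by the squared norm of one. A suitable choice of covariances makes this inner product $O(V/\sqrt d)$ in $L^k$, however irregular the set is.

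The use of a Brownian motion in a space of matrices of dimension $\asymp d^2$ is inspired by \cite{K25}. Our choice of covariances resembles the normalization in Eldan's stochastic localization \cite{El}. The Cauchy--Schwarz argument in Lemma \ref{CS} is in the spirit of the principle that bounded independence plus noise fools products \cite{HLV}, \cite{FK}. In Lemma \ref{BL} we use the Brascamp--Lieb inequality in the way introduced by Ball \cite{Ball}.

\subsection{Organization of the paper}

In Section \ref{ROGERSSEC} we bound the contribution of linearly dependent vectors to moments of order up to a constant times $d$. The random shears are constructed in Section \ref{SHEARSEC}. Theorem \ref{MAIN} is proved in Section \ref{MAINSEC}, and Proposition \ref{BALL} and the upper bound in Theorem \ref{MH} in Section \ref{OPPSEC}.

\section{Bounds on the terms in Rogers' formula}\label{ROGERSSEC}

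\subsection{Preliminaries}

From now on $d$ is sufficiently large. Vectors are rows, and $M[x]=xM\trans x$ for a symmetric matrix $M$. Let $\cH=\{x\in\R^d:x_1>0\}$ and $L_+=L\cap\cH$. Functions on $\cH$ are extended by zero to $\R^d$, and $\|\cdot\|$, $\langle\cdot,\cdot\rangle$ refer to $L^2(\cH)$. We write
\begin{align*}
\widehat f(L)=\sum_{x\in L_+}f(x),\qquad f^P=\prod_{x\in P}f(x)\quad(P\subset L_+).
\end{align*}
We use the following mean value formula (\cite{Siegel}, \cite{R55}, \cite{S57}): for $1\leq m<d$ and measurable $F\geq0$,
\begin{align}\label{SIEGEL}
\int_{X_1}\sum_{\substack{y_1,\ldots,y_m\in L\\ \text{linearly independent}}}F(y_1,\ldots,y_m)\,d\mu(L)=\int_{(\R^d)^m}F.
\end{align}

By a \emph{type} of length $j$ and rank $m\geq1$ we mean a tuple $\fa=(a_1,\ldots,a_j)$ of vectors generating $\Z^m$, taken up to the action of $\GL_m(\Z)$. Any tuple generating a free abelian group of rank $m$ has a type. Fix a representative of $\fa$. The tuples of type $\fa$ in $L$ are then in bijection with the $m\times d$ matrices $Y$ whose rows are independent vectors of $L$, through $x_i=a_iY$. So if $m<d$, then by \eqref{SIEGEL} the sum of $f(x_1)\cdots f(x_j)$ over these tuples has mean
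\begin{align*}
I_\fa(f)=\int_{\R^{m\times d}}\prod_{i=1}^jf(a_iY)\,dY.
\end{align*}

Call $\fa$ \emph{simple} if $a_i\neq0$ and $a_i\neq\pm a_{i'}$ for $i\neq i'$. Points of $L_+$ are distinct if and only if their type is simple. Call an index $i$ \emph{free} if $a_i$ is not in the real span of the other vectors, and call $\fa$ \emph{reduced} if it is simple and has no free index. Put $\omega_0(f)=1$ and
\begin{align*}
\omega_j(f)=\sum_{\fa\text{ reduced of length }j}I_\fa(f)\qquad(j\geq1).
\end{align*}
Thus $\omega_1=0$, and $\omega_j(f)$ is the integral of $f^{\otimes j}$ against a positive measure.

If $i$ is free then $\Z a_i$ is a direct complement to the group generated by the other vectors, and so $I_\fa(f)$ has a factor $\int f$. Hence a simple type amounts to a set of free indices together with a reduced type on the remaining ones, if any. We obtain Rogers' formula in the form
\begin{align}\label{ROGERS}
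\int_{X_1}\sum_{\substack{P\subset L_+\\\#P=n}}f^P\,d\mu=\sum_{j=0}^n\frac{(\int f)^{n-j}}{(n-j)!}\,\frac{\omega_j(f)}{j!}\qquad(f\geq0,\ n<d).
\end{align}
The types contributing to $\omega_2$ are pairs $(a,b)\neq(1,1)$ of coprime positive integers, and $I_{(a,b)}(f)\leq(ab)^{-d/2}\|f\|^2$. Therefore
\begin{align}\label{VAR}
\int_{X_1}\Bigl(\widehat f-\int f\Bigr)^2d\mu=\|f\|^2+\omega_2(f)\leq\zeta(d/2)^2\|f\|^2\leq2\|f\|^2.
\end{align}

The sieve of \cite{S58} needs only types of rank at least $j-1$. We need all ranks, and the aim of this section is the following bound.

\begin{prop}\label{OMEGA}
There is an absolute constant $0<\eta\leq\frac1{96}$ such that the following holds for $2\leq j\leq\eta d$. If $0\leq f\leq1$ and $\int f\leq v$, where $v\geq1$, then
\begin{align}\label{OMEGA1}
\omega_j(f)\leq j^{-12\eta d}v^{j-1}.
\end{align}
If $0\leq f\leq4$ and $\int f\leq d^{3/2}$, then
\begin{align}\label{OMEGA2}
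\omega_j(f)\leq j^{-9\eta d}.
\end{align}
\end{prop}

In particular, for $n\leq\eta d$, \eqref{ROGERS} converges absolutely and holds for all bounded integrable $f$. Let $F$ be a formal power series in one or several variables, without constant term, whose coefficients are bounded integrable functions on $\cH$. By polarization,
\begin{align}\label{GEN}
\int_{X_1}\prod_{x\in L_+}\bigl(1+F(x)\bigr)\,d\mu=e^{\int F}\sum_{j\geq0}\frac{\omega_j(F)}{j!}
\qquad\text{in all total degrees}\leq\eta d.
\end{align}

\subsection{The height of a type}

For a type of length $j$ and rank $m$ we define the \emph{height}
\begin{align*}
t(\fa)=\max\Bigl\{\det\Bigl(\sum_{i=1}^jc_i\trans a_ia_i\Bigr) : c_i\geq0,\ \sum_{i=1}^jc_i=m\Bigr\}\geq1.
\end{align*}
Let $M=\sum c_i\trans a_ia_i$ be a maximizer. The derivative of $\log\det M$ with respect to $c_i$ is $M^{-1}[a_i]$, and $\sum c_iM^{-1}[a_i]=m$. Hence $M^{-1}[a_i]\leq1$ for all $i$, with equality when $c_i>0$. Put $u_i=a_iM^{-1/2}$. Then
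\begin{align}\label{JOHN}
|u_i|\leq1,\qquad|u_i|=1\ \text{ if }c_i>0,\qquad\sum c_i\trans u_iu_i=1_m,
\end{align}
and the $u_i$ generate a lattice $\Lambda\subset\R^m$ of covolume $t(\fa)^{-1/2}$. Note that \eqref{JOHN} forces $c_i\leq1$.

\begin{lem}\label{BL}
If $0\leq f\leq1$ then $I_\fa(f)\leq t(\fa)^{-d/2}(\int f)^m$.
\end{lem}
\begin{proof}
The geometric Brascamp--Lieb inequality states that, under \eqref{JOHN},
\begin{align*}
\int_{\R^{m\times d}}\prod_{c_i>0}f_i(u_iY)^{c_i}\,dY\leq\prod_{c_i>0}\Bigl(\int_{\R^d}f_i\Bigr)^{c_i}\qquad(f_i\geq0).
\end{align*}
(For $d=1$ see \cite{Ball}; the general case follows by integrating over one column of $Y$ at a time.) Substitute $M^{-1/2}Y$ for $Y$ in $I_\fa(f)$, and use $f\leq f^{c_i}$ if $c_i>0$ and $f\leq1$ otherwise.
\end{proof}

Next we show that there are few types of small height.

\begin{lem}\label{COUNT}
Let $1\leq m\leq j$. The sum of $t(\fa)^{-3j}$ over all types of length $j$ and rank $m$ for which $a_1,\ldots,a_m$ are independent is at most $(200m^3)^j$.
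\end{lem}
\begin{proof}
Such a type is determined by the coordinate vectors $b_{m+1},\ldots,b_j\in\Q^m$ of $a_{m+1},\ldots,a_j$ in the basis $a_1,\ldots,a_m$. Put $\ve=j^{-1}\log(2m)$, and for $m\leq l\leq j$ set
\begin{align*}
\Gamma_l=\Z^m+\sum_{m<i\leq l}\Z b_i,\qquad M_l=1_m+\ve\sum_{m<i\leq l}\trans b_ib_i,\qquad h_l=[\Gamma_l:\Z^m]^2\det M_l.
\end{align*}
Weights $c_i$ proportional to $1$ for $i\leq m$ and to $\ve$ for $i>m$ give
\begin{align}\label{TH}
t(\fa)\geq(1+\ve j/m)^{-m}h_j\geq\frac{h_j}{2m}.
\end{align}
We claim that for fixed $b_{m+1},\ldots,b_l$ and any $s\geq2j$,
\begin{align}\label{STEP}
\sum_{b_{l+1}\in\Q^m}h_{l+1}^{-s}\leq25\,h_l^{-s+1/2}.
\end{align}
Applying this $j-m$ times, starting with $s=3j$ and ending at $h_m=1$, gives $\sum h_j^{-3j}\leq25^j$. The lemma then follows from \eqref{TH}.

To prove \eqref{STEP}, let $n$ be the order of $b_{l+1}$ modulo $\Gamma_l$ and put $\gamma=nb_{l+1}\in\Gamma_l$. The pair $(n,\gamma)$ determines $b_{l+1}$, and $h_{l+1}=h_l(n^2+\ve M_l^{-1}[\gamma])$. Let $\vartheta(\tau)=\sum_{i\in\Z}e^{-\tau i^2}$. Since $\Gamma_l^*\subset\Z^m$ and $M_l\geq1_m$, Poisson summation gives
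\begin{align*}
\sum_{\gamma\in\Gamma_l}e^{-\tau M_l^{-1}[\gamma]}=h_l^{1/2}\Bigl(\frac\pi\tau\Bigr)^{m/2}\sum_{y\in\Gamma_l^*}e^{-\pi^2M_l[y]/\tau}\leq h_l^{1/2}\vartheta(\tau)^m.
\end{align*}
Now $\vartheta(\tau)$ is decreasing, $\sqrt\tau\,\vartheta(\tau)$ is increasing, and $\vartheta(\ve j)\leq1+2/m$. Hence $\vartheta(\ve\tau)^m\leq e^2(1+(j/\tau)^m)$ for all $\tau>0$. The left hand side of \eqref{STEP} is therefore at most $h_l^{-s+1/2}$ times
\begin{align*}
\sum_{n\geq1}\frac1{\Gamma(s)}\int_0^\infty\tau^{s-1}e^{-\tau n^2}\vartheta(\ve\tau)^m\,d\tau
\leq e^2\sum_{n\geq1}\Bigl(n^{-2s}+\frac{j^m\Gamma(s-m)}{\Gamma(s)}n^{2m-2s}\Bigr).
\end{align*}
As $s-m\geq j$, this is at most $2e^2\zeta(2)<25$.
\end{proof}

\begin{lem}\label{HEIGHT}
There is an absolute constant $C_0\geq1$ such that $j\leq t(\fa)^{C_0}$ for every reduced type $\fa$ of length $j$.
\end{lem}
\begin{proof}
Write $t=t(\fa)$ and let $m<j$ be the rank. We prove the three inequalities
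\begin{align}\label{THREE}
t\geq\tfrac65,\qquad m\leq23t^2,\qquad j\leq(200m^3t^3)^2,
\end{align}
which together imply the lemma.

We may assume that $u_1,\ldots,u_m$ are independent. Let $q$ be the index in $\Lambda$ of the lattice which they generate, and let $G$ be their Gram matrix, with eigenvalues $\lambda_1\leq\dots\leq\lambda_m$. Then $\tr G\leq m$ and $\det G=q^2/t$. Using $\lambda_l\leq e^{\lambda_l-1}$ for $l\geq2$ we get
\begin{align}\label{DET}
q^2/t\leq\lambda_1e^{1-\lambda_1}\leq1.
\end{align}
Let $b_i\in q^{-1}\Z^m$ be the coordinate vector of $u_i$ in the basis $u_1,\ldots,u_m$. Then $\lambda_1|b_i|^2\leq|u_i|^2\leq1$.

If $q\geq2$ then $t\geq4$. If $q=1$ then $|b_{m+1}|^2\geq2$, since $\fa$ is simple; so $\lambda_1\leq\frac12$, and \eqref{DET} gives $t\geq2e^{-1/2}>\frac65$. This proves the first inequality.

For the second, note that $|qb_i|^2\leq q^2/\lambda_1\leq et$ by \eqref{DET}. So each $b_i$ has at most $et$ non-zero coordinates. The $b_i$ lie in at most $q\leq\sqrt t$ classes modulo $\Z^m$. Hence, for all but at most $et^{3/2}$ indices $l\leq m$, the $l$th coordinate of every $b_i$ is an integer. Let $y_1,\ldots,y_m$ be the basis dual to $u_1,\ldots,u_m$, and consider such an index $l$. As $l$ is not free, there are $i\neq l$ and $u=\pm u_i$ with $y_l\cdot u\geq1$. The vector $u_l-u\in\Lambda$ is non-zero since $\fa$ is simple. Completing it to an independent system by $m-1$ of the vectors $u_1,\ldots,u_m$, we see from Hadamard's inequality that $|u_l-u|\geq t^{-1/2}$. So the midpoint $w$ of $u_l$ and $u$ has $|w|^2\leq1-\frac1{4t}$ and $y_l\cdot w\geq1$, whence $|y_l|^2\geq1+\frac1{4t}$. For the other indices we still have $|y_l|\geq1$. Thus
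\begin{align}\label{TRLOW}
\tr G^{-1}-m=\sum_l\bigl(|y_l|^2-1\bigr)\geq\frac{m-et^{3/2}}{4t}.
\end{align}
On the other hand $\prod_l\frac{1+\lambda_l}2\leq1$, since $\tr G\leq m$. Therefore
\begin{align*}
1+\frac14\sum_l\bigl(\lambda_l+\lambda_l^{-1}-2\bigr)\leq\prod_l\frac{(1+\lambda_l)^2}{4\lambda_l}\leq\frac1{\det G}\leq t.
\end{align*}
Also $\sum(1-\lambda_l)\leq-\log\det G\leq\log t$. It follows that $\tr G^{-1}-m\leq4(t-1)+\log t\leq5t$. With \eqref{TRLOW} this gives $m\leq23t^2$.

The third inequality is trivial if $j<2m$. Otherwise consider the tuples $(a_1,\ldots,a_m,a_{i_1},\ldots,a_{i_{j-m}})$ with arbitrary indices $i_1,\ldots,i_{j-m}\leq j$. They have $j^{j-m}\geq j^{j/2}$ distinct types. Each of these has height at most $t$, since passing to the sublattice generated by the tuple can only decrease the determinants. Lemma \ref{COUNT} now gives $j^{j/2}t^{-3j}\leq(200m^3)^j$.
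\end{proof}

\begin{proof}[Proof of Proposition \ref{OMEGA}]
Take $\eta=(96C_0)^{-1}$. A reduced type has rank at most $j-1$, and $d/2-3j\geq d/4$. There are at most $2^j$ choices for the positions of a maximal independent subsystem. So Lemmas \ref{BL}, \ref{COUNT} and \ref{HEIGHT} give
\begin{align*}
\omega_j(f)\leq v^{j-1}j^{-d/(4C_0)}(400j^3)^j\leq v^{j-1}j^{12j-24\eta d},
\end{align*}
which proves \eqref{OMEGA1}. For \eqref{OMEGA2} apply \eqref{OMEGA1} to $f/4$ with $v=d^{3/2}$. We have $(4v)^j\leq d^{2j}\leq j^{3\eta d}$ for large $d$, because $j/\log j\leq\eta d/\log(\eta d)$.
\end{proof}

\section{Smoothing by random shears}\label{SHEARSEC}

Write $x=(u,v)\in\R^{d_1}\times\R^{d_2}$, where $d_1=\lfloor d/2\rfloor$ and $d_2=d-d_1$. We identify the space of $d_1\times d_2$ matrices with $\R^D$, where $D=d_1d_2\geq d^2/5$. For $A\in\R^D$ put
\begin{align*}
(U_Af)(u,v)=f(u,v+uA).
\end{align*}
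The underlying linear maps lie in $\SL_d(\R)$ and preserve $\cH$, and $U_AU_B=U_{A+B}$.

Fix $V>0$, and let $\cF$ be the set of measurable functions $f:\cH\to[0,1]$ with $\int f=V$. It is convex and invariant under every $U_A$. For $f,g\in\cF$ we have $\|f\|^2\leq V$ and $\|f-g\|^2\leq2V$.

The next proposition smooths a function in such a way that it loses $L^2$-norm at the same rate in each of the $D$ directions. No regularity is assumed.

\begin{prop}\label{FLOW}
Given $\phi\in\cF$ and $\ve>0$, there exist $s_*>0$, functions $\phi_s\in\cF$ and an increasing family of positive definite $D\times D$ matrices $\Sigma_s$ $(0\leq s<s_*)$ such that
\begin{align}\label{FLOW1}
\int|\phi_0-\phi|<\ve,\qquad\|\phi_s\|^2=D(s_*-s),
\end{align}
and the following holds. If $0\leq r\leq s<s_*$ and $A$ is a centered Gaussian vector with covariance $\Sigma_s-\Sigma_r$, then for all real $w\in L^2(\cH)$ and $k\geq2$,
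\begin{align}\label{FLOW2}
\Bigl(\E\bigl|\langle U_A\phi_r-\phi_s,w\rangle\bigr|^k\Bigr)^{1/k}\leq\sqrt{kV/D}\;\|w\|.
\end{align}
\end{prop}
\begin{proof}
Let $\widetilde f(u,y)$ be the unitary Fourier transform of $f$ in the variable $v$, and put $\xi=\trans u\,y\in\R^D$. Then $U_A$ multiplies $\widetilde f$ by $e^{iA\cdot\xi}$. Note that if $A\neq0$ then $A\cdot\xi\neq0$ for almost all $(u,y)$.

For $\Sigma>0$ let $\phi^\Sigma\in\cF$ be the mean of $U_A\phi$ over a centered Gaussian $A$ of covariance $\Sigma$. Its transform is $e^{-\Sigma[\xi]/2}\widetilde\phi$. The $D\times D$ matrix
\begin{align*}
K(\Sigma)=\int\trans\xi\,\xi\;e^{-\Sigma[\xi]}\,|\widetilde\phi|^2\,du\,dy
\end{align*}
is finite and positive definite, and it is a smooth function of $\Sigma>0$. Take $\Sigma_0$ to be a multiple of the identity, so small that $\int|\phi^{\Sigma_0}-\phi|<\ve$. Let $\Sigma_s$, $0\leq s<s_*$, be the maximal solution of
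\begin{align*}
\frac{d\Sigma_s}{ds}=K(\Sigma_s)^{-1},
\end{align*}
and set $\phi_s=\phi^{\Sigma_s}$, $K_s=K(\Sigma_s)$. Then $\frac d{ds}\|\phi_s\|^2=-\tr(K_s^{-1}K_s)=-D$, so $s_*\leq V/D$.

The family $\Sigma_s$ is increasing. It is unbounded, since otherwise it would converge to a positive definite matrix and the solution could be continued. Choose $s_n\to s_*$ such that unit eigenvectors for the largest eigenvalues of $\Sigma_{s_n}$ converge, say to $A_0$. Then $\Sigma_{s_n}[\xi]\to\infty$ whenever $A_0\cdot\xi\neq0$. By dominated convergence $\|\phi_{s_n}\|\to0$, and \eqref{FLOW1} follows.

To prove \eqref{FLOW2}, let $A_\tau$, $0\leq\tau\leq s-r$, be the continuous centered Gaussian process with independent increments and covariance $\Sigma_s-\Sigma_{s-\tau}$. The function
\begin{align*}
\Phi(\tau,A)=\langle U_A\phi_{s-\tau},w\rangle=\int e^{iA\cdot\xi-\Sigma_{s-\tau}[\xi]/2}\,\widetilde\phi\;\overline{\widetilde w}\,du\,dy
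\end{align*}
is real, bounded and smooth, and this formula shows that $\Phi(\tau,A_\tau)$ is a martingale. By It\^o's formula its quadratic variation grows at the rate $K_{s-\tau}^{-1}[\nabla_A\Phi]$. By Cauchy--Schwarz,
\begin{align*}
(B\cdot\nabla_A\Phi)^2\leq K_{s-\tau}[B]\,\|w\|^2\qquad\text{for all }B\in\R^D.
\end{align*}
Taking $B=(\nabla_A\Phi)K_{s-\tau}^{-1}$ we see that the rate is at most $\|w\|^2$. So the total increment $X=\langle U_{A_{s-r}}\phi_r-\phi_s,w\rangle$ satisfies $\E e^{\lambda X}\leq e^{\lambda^2b^2/2}$ for all real $\lambda$, where $b^2=\|w\|^2V/D$. Finally use $|X|^k\leq(k/(e\lambda))^k(e^{\lambda X}+e^{-\lambda X})$ with $\lambda=\sqrt k/b$. This gives $\E|X|^k\leq2e^{-k/2}(b\sqrt k)^k\leq(b\sqrt k)^k$.
\end{proof}

\section{Taylor expansion at a moving base point; proof of Theorem \ref*{MAIN}}\label{MAINSEC}

Let $k$ be the largest even integer with $2k\leq\eta d$. For $f\in\cF$ set
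\begin{align*}
Z(f)=\int_{X_1}\prod_{x\in L_+}\bigl(1-f(x)\bigr)\,d\mu(L).
\end{align*}
The main part of Theorem \ref{MAIN} is the following estimate.

\begin{prop}\label{ZPROP}
If $0<V\leq d^{11/10}$, then for every $\phi\in\cF$,
\begin{align*}
\bigl|Z(\phi)-e^{-V}\bigr|\leq2^{-9\eta d}e^{-V}+d^{-k/13}.
\end{align*}
\end{prop}

We assume $0<V\leq d^{11/10}$ until this has been proved.

\subsection{Three lemmas on the Taylor polynomial}

Let $f\in\cF$ and $\psi\in\cF-\cF$; thus $|\psi|\leq1$, $\int|\psi|\leq2V$ and $\int\psi=0$. For $0\leq n\leq k$ put
\begin{align*}
e_n(f;\psi)=\sum_{\substack{P\subset L_+\\\#P=n}}\psi^P(1-f)^{L_+\setminus P},\qquad Z_n(f;\psi)=\int_{X_1}e_n(f;\psi)\,d\mu.
\end{align*}
We have $|e_n(f;\psi)|\leq\widehat{|\psi|}{}^{\,n}$. By \eqref{ROGERS} and Proposition \ref{OMEGA}, the moments of $\widehat{|\psi|}$ of order at most $2k$ are bounded in terms of $d$ only. This justifies the interchanges of sums, integrals and derivatives below. The Taylor polynomial of $Z$ of degree $k-1$ at $f$, evaluated at $g\in\cF$, is
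\begin{align*}
T(f,g)=\sum_{n=0}^{k-1}Z_n(f;f-g).
\end{align*}
Clearly $T(f,f)=Z(f)$. The invariance of $\mu$ gives
\begin{align}\label{INV}
T(U_Af,U_Ag)=T(f,g).
\end{align}

\begin{lem}\label{DIFFUSE}
For fixed $d$ and $V$, as $\|f\|\to0$ with $f\in\cF$,
\begin{align*}
\sup_{g\in\cF}\bigl|T(f,g)-e^{-V}\bigr|\leq2^{-9\eta d}e^{-V}+o(1).
\end{align*}
\end{lem}
\begin{proof}
Put $\psi=f-g$. If $\#P\leq k$ then $|(1-f)^{L_+\setminus P}-e^{-\widehat f}|\leq\sum_Pf+\widehat{f^2}$. Hence
\begin{align*}
\bigl|(1-f)^{L_+\setminus P}-e^{-V}\bigr|\leq\Delta:=\min\Bigl(1,\ \bigl(k\widehat{f^2}\bigr)^{1/2}+\widehat{f^2}+|\widehat f-V|\Bigr).
\end{align*}
By \eqref{SIEGEL} and \eqref{VAR}, $\int\Delta^2d\mu\leq\int\Delta\,d\mu\to0$. So Cauchy--Schwarz, \eqref{ROGERS} and $\int\psi=0$ give, uniformly in $g$,
\begin{align*}
Z_n(f;\psi)=e^{-V}\int_{X_1}\sum_{\#P=n}\psi^P\,d\mu+o(1)=e^{-V}\frac{\omega_n(\psi)}{n!}+o(1).
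\end{align*}
Now sum over $n<k$ and use $\omega_0=1$, $\omega_1=0$ and \eqref{OMEGA2}.
\end{proof}

\begin{lem}\label{BASE}
Let $f_0,f_1,g\in\cF$ and $f_\theta=(1-\theta)f_0+\theta f_1$. Then
\begin{align*}
T(f_1,g)-T(f_0,g)=-\int_0^1\frac\partial{\partial\lambda}Z_k(f_\theta;f_\lambda-g)\Big|_{\lambda=\theta}\,d\theta.
\end{align*}
\end{lem}
\begin{proof}
Put $S_{-1}=0$ and
\begin{align*}
S_n=\sum_{\#P=n}\ \sum_{x\in L_+\setminus P}(f_1-f_0)(x)\,(f_\theta-g)^P(1-f_\theta)^{L_+\setminus(P\cup\{x\})}.
\end{align*}
At $\lambda=\theta$, the partial derivatives of $e_n(f_\theta;f_\lambda-g)$ with respect to $\lambda$ and $\theta$ are $S_{n-1}$ and $-S_n$. Hence the derivative of $\sum_{n<k}e_n(f_\theta;f_\theta-g)$ telescopes to $-S_{k-1}$. Integrate over $\theta$ and $L$.
\end{proof}

The next lemma is the key step. It bounds the term of top degree, averaged over a random direction $\psi$, in terms of the overlap of two independent directions.

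\begin{lem}\label{CS}
Let $f\in\cF$ be fixed. Let $\psi$ be a jointly measurable random element of $\cF-\cF$, let $\psi'$ be an independent copy, and put $\sigma=(\E\langle\psi,\psi'\rangle^k)^{1/k}$. Then
\begin{align*}
\bigl|\E Z_k(f;\psi)\bigr|^2\leq\sum_{l=0}^k\frac{(2\sigma)^l}{l!}\max(1,k-l)^{-9\eta d}.
\end{align*}
\end{lem}
\begin{proof}
Fix $L$ with $\widehat f<\infty$ and $\E\widehat{|\psi|}{}^{\,k}<\infty$; this holds for almost all $L$. Form a random finite set $\mathcal R\subset L_+$ by including each $x$ independently with probability $f(x)$. Then $(1-f)^{L_+\setminus P}$ is the probability that $\mathcal R\subset P$. So $\E e_k(f;\psi)$ is the mean of $b(\mathcal R)$, where
\begin{align*}
b(R)=\sum_{P\supset R,\ \#P=k}\E\psi^P.
\end{align*}
The probability that $\mathcal R=R$ is at most $f^R$. By Cauchy--Schwarz,
\begin{align*}
\bigl|\E e_k(f;\psi)\bigr|^2\leq\sum_Rf^Rb(R)^2=\E\sum_{\#P=\#P'=k}\psi^P(\psi')^{P'}(1+f)^{P\cap P'}.
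\end{align*}
The last sum is the coefficient of $(zz')^k$ in $\prod_{x\in L_+}(1+F(x))$, where
\begin{align*}
F=z\psi+z'\psi'+zz'(1+f)\psi\psi'.
\end{align*}
Since $\int\psi=\int\psi'=0$, we have $\int F=zz'\kappa$ with $\kappa=\int(1+f)\psi\psi'$. Integrating over $L$, and using Jensen's inequality and \eqref{GEN}, we obtain
\begin{align}\label{CS1}
\bigl|\E Z_k(f;\psi)\bigr|^2\leq\E\sum_{l=0}^k\frac{\kappa^l}{l!}\beta_{k-l},
\end{align}
where $\beta_n$ is the coefficient of $(zz')^n$ in $\sum_j\omega_j(F)/j!$.

We have $\beta_0=1$. For $n\geq1$ only the terms with $\max(n,2)\leq j\leq2n$ contribute to $\beta_n$. Every coefficient of $\omega_j(F)$ is at most $\omega_j(h)$ in absolute value, where $h=|\psi|+|\psi'|+2|\psi\psi'|$. As $h\leq4$ and $\int h\leq8V\leq d^{3/2}$, \eqref{OMEGA2} gives $|\beta_n|\leq n^{-9\eta d}$. Finally,
\begin{align*}
\E\kappa^k=\int_{\cH^k}\prod_{i=1}^k\bigl(1+f(x_i)\bigr)\Bigl(\E\prod_{i=1}^k\psi(x_i)\Bigr)^2dx_1\cdots dx_k\leq2^k\,\E\langle\psi,\psi'\rangle^k.
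\end{align*}
Since $k$ is even, $\E|\kappa|^l\leq(2\sigma)^l$ for $l\leq k$. Insert these bounds in \eqref{CS1}.
\end{proof}

\subsection{Proof of Proposition \ref*{ZPROP}}

Given $\phi$ and $\ve>0$, take $\phi_s$ and $\Sigma_s$ as in Proposition \ref{FLOW}. Set
\begin{align*}
Y(s)=\E\,T(\phi_s,U_A\phi_0),
\end{align*}
where $A$ is centered Gaussian with covariance $\Sigma_s-\Sigma_0$. Then $Y(0)=Z(\phi_0)$, and by \eqref{FLOW1} and Lemma \ref{DIFFUSE},
\begin{align}\label{END}
\limsup_{s\to s_*}\bigl|Y(s)-e^{-V}\bigr|\leq2^{-9\eta d}e^{-V}.
\end{align}
We will prove that
\begin{align}\label{INCR}
|Y(s)-Y(r)|\leq2k^2d^{-k/12}\qquad\text{if }\:0\leq r<s<s_*,\ \ s-r\leq s_*/d.
\end{align}
This suffices. Indeed, any $s<s_*$ is reached from $0$ in $d$ such steps, and $2dk^2d^{-k/12}\leq d^{-k/13}$; so \eqref{END} gives the proposition for $\phi_0$. Also $|Z(\phi)-Z(\phi_0)|\leq\int|\phi-\phi_0|<\ve$ by \eqref{SIEGEL}, and $\ve$ is arbitrary.

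To prove \eqref{INCR}, let $A,A',B$ be independent centered Gaussian vectors, where $A$ and $A'$ have covariance $\Sigma_r-\Sigma_0$, and $B$ has covariance $\Sigma_s-\Sigma_r$. Put
\begin{align*}
f_0=U_B\phi_r,\qquad f_1=\phi_s,\qquad g=U_{A+B}\phi_0.
\end{align*}
Then $Y(s)=\E\,T(f_1,g)$, and $Y(r)=\E\,T(f_0,g)$ by \eqref{INV}. Hence by Lemma \ref{BASE},
\begin{align*}
Y(s)-Y(r)=-\int_0^1W_\theta'(\theta)\,d\theta,\qquad\text{where }\:W_\theta(\lambda)=\E Z_k(f_\theta;f_\lambda-g).
\end{align*}
Each $W_\theta$ is a polynomial of degree at most $k$. By Markov's inequality for polynomials, $\max_{[0,1]}|W_\theta'|\leq2k^2\max_{[0,1]}|W_\theta|$. So it remains to show that
\begin{align}\label{WB}
|W_\theta(\lambda)|^2\leq d^{-k/6}\qquad(0\leq\theta,\lambda\leq1).
\end{align}

Write $\alpha=\phi_r-U_A\phi_0$, $\delta=f_1-f_0$ and $\psi=f_\lambda-g=U_B\alpha+\lambda\delta$. Define $\alpha'$ and $\psi'$ in the same way, with $A'$ in place of $A$. Expanding $\|\delta\|^2$ we find
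\begin{align*}
\langle\psi,\psi'\rangle=\langle U_B\alpha,\psi'\rangle+\lambda\langle U_B\alpha',\delta\rangle-2\lambda^2\langle U_B\phi_r-\phi_s,\phi_s\rangle+\lambda^2\bigl(\|\phi_r\|^2-\|\phi_s\|^2\bigr).
\end{align*}
We apply \eqref{FLOW2} to the first three terms, with respect to $A$, $A'$ and $B$ respectively, keeping the other variables fixed. Here $\|\psi'\|,\|\delta\|\leq\sqrt{2V}$ and $\|\phi_s\|\leq\sqrt V$. The last term is at most $D(s-r)\leq V/d$. Since $k\leq d/192$ and $D\geq d^2/5$, it follows that
\begin{align}\label{OVERLAP}
\bigl(\E\langle\psi,\psi'\rangle^k\bigr)^{1/k}\leq5V\sqrt{k/D}+\frac Vd\leq\frac V{\sqrt d}\leq\sigma_0:=d^{3/5}.
\end{align}

Conditionally on $B$, the function $f_\theta$ is fixed and $\psi,\psi'$ are independent and identically distributed. So Lemma \ref{CS} applies, with a number $\sigma=\sigma(B)$ which by \eqref{OVERLAP} satisfies $\E\sigma^l\leq\sigma_0^l$ for $l\leq k$. We average over $B$ and split the sum at $l=k/2$. This gives
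\begin{align*}
|W_\theta(\lambda)|^2\leq\sum_{l=0}^k\frac{(2\sigma_0)^l}{l!}\max(1,k-l)^{-9\eta d}\leq e^{2\sigma_0}\Bigl((k/2)^{-9\eta d}+\frac{(2\sigma_0)^{k/2}}{(k/2)!}\Bigr).
\end{align*}
Since $k\asymp d$, the last fraction is at most $(4e\sigma_0/k)^{k/2}=e^{O(k)}d^{-k/5}$, and the term before it is smaller still. This proves \eqref{WB} for large $d$, and completes the proof of Proposition \ref{ZPROP}. \hfill$\square$

\subsection{Proof of Theorem \ref*{MAIN}}

We may assume $V>0$. Let $\chi$ be the indicator function of $(\fC\cup(-\fC))\cap\cH$. Then $\int\chi=V$. Almost no lattice has a non-zero point in $\partial\cH$, so $p(\fC)=Z(\chi)$. By Proposition \ref{ZPROP} there is an absolute constant $c_1>0$ such that
\begin{align}\label{WEAK}
\bigl|p(\fC)-e^{-V}\bigr|\leq e^{-c_1d}e^{-V}+d^{-c_1d}
\end{align}
for $V\leq d^{11/10}$. If $V>d^{11/10}$, we pass to a subset of volume $d^{11/10}$ of the support of $\chi$ and get $p(\fC)\leq2e^{-d^{11/10}}+d^{-c_1d}$. So, after decreasing $c_1$, \eqref{WEAK} holds for all $V$. This proves \eqref{MAINRES} for $V\leq d^{c_1d/2}$, with any $c<c_1/2$.

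Now let $V>d^{c_1d/2}$, and put $n=2\lfloor\sqrt d\rfloor$. By \eqref{GEN} with $F=(e^z-1)\chi$, the moment $\int(\widehat\chi-V)^n\,d\mu$ is $n!$ times the coefficient of $z^n$ in
\begin{align*}
\sum_{l,j\geq0}V^l\omega_j(\chi)\,\frac{(e^z-1-z)^l}{l!}\,\frac{(e^z-1)^j}{j!}.
\end{align*}
Only terms with $2l+j\leq n$ contribute. The term $(l,j)=(0,n)$ contributes $\omega_n(\chi)\leq d^{-6\eta d}V^{n-1}$ to the moment, by \eqref{OMEGA1}. In all other terms $V^l\omega_j(\chi)\leq V^{n-2}$. The remaining power series have non-negative coefficients, and their sum at $z=1$ is $e^{2e-3}<12$. Hence
\begin{align*}
p(\fC)\leq V^{-n}\int_{X_1}(\widehat\chi-V)^n\,d\mu\leq\frac{d^{-6\eta d}}V+\frac{12\,n!}{V^2}.
\end{align*}
Since $n!=d^{O(\sqrt d)}$, $e^{-V}\leq2V^{-2}$ and $V>d^{c_1d/2}$, \eqref{MAINRES} again holds if $c$ is small enough. The last assertion of the theorem follows because $d^{-cd}\leq d^{-cd/2}e^{-V}$ for $V\leq\frac c2d\log d$. \hfill$\square$

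\section{Bounds in the opposite direction; proof of Proposition \ref*{BALL} and Theorem \ref*{MH}}\label{OPPSEC}

We write $v_d$ for the volume of the unit ball, so that $v_d^2\sim(\pi d)^{-1}(2\pi e/d)^d$.

\subsection{Proof of Proposition \ref*{BALL}}

As in the lower bounds of \cite[Sec.\ 2]{St}, we use lattices which lie in widely spaced hyperplanes. Let $\fC$ be the ball with radius $R$ and center $(2R,0,\ldots,0)$, where $v_dR^d=V$. Let $\fC'\subset\cH$ be the ball with radius $\frac1{20R}$ and center $(\frac1{4R},0,\ldots,0)$. Then $\frac1{10}\leq x\cdot y\leq\frac9{10}$ for all $x\in\fC$, $y\in\fC'$. So $L$ avoids $\fC$ whenever the dual lattice $L^*$ meets $\fC'$.

The volume of $\fC'$ is $v=20^{-d}v_d^2/V$. Since $2\pi e>10$, we have $3(2d)^{-d}V^{-1}\leq v\leq1$ for large $d$. The map $L\mapsto L^*$ preserves $\mu$. By \eqref{VAR} and Cauchy--Schwarz, $L^*$ therefore meets $\fC'$ with probability at least $v^2/(v^2+2v)\geq v/3$. \hfill$\square$

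\subsection{A star body with no admissible lattice}

It remains to prove the upper bound in Theorem \ref{MH}. We take a random union of thin cones and apply a union bound over a net of lattices. Put $r=\sqrt d/5$, $R=2\sqrt d$, $\delta=\frac1{250}$ and $\rho(t)=e^{-\pi t^2/4}$. We include in our set the closed ball of radius $r$ about the origin, which has volume less than $1$. So we need only consider the set $X'$ of those $L\in X_1$ whose non-zero vectors are all longer than $r$. For $L\in X'$ let $P(L)$ be the set of primitive vectors of length at most $R$.

\begin{lem}\label{MASS}
If $L\in X'$ then $\sum_{x\in P(L)}\rho(|x|)\geq2^{d-2}$, and the angle between any two vectors of $P(L)$ exceeds $2\delta$.
\end{lem}
\begin{proof}
We argue as in Banaszczyk \cite{Ban}. Let $\Theta(s)=\sum_{x\in L}e^{-\pi|x|^2/s^2}$. By Poisson summation, $s^{-d}\Theta(s)$ is decreasing and at least $1$. Hence $\Theta(2)\geq2^d$, and the vectors with $|x|>R$ contribute at most $e^{-3\pi d/4}\Theta(4)\leq5^{-d}\Theta(2)$ to $\Theta(2)$. So those with $0<|x|\leq R$ contribute at least $2^{d-1}$. The first claim follows, as $\sum_{n\geq1}\rho(nt)\leq2\rho(t)$ for $t>r$. Two non-parallel vectors of $L$ span a parallelogram of area at least $\frac{\sqrt3}2r^2$. If both lie in $P(L)$, the sine of their angle is thus at least $\frac{\sqrt3}{200}>2\delta$. Distinct parallel primitive vectors have angle $\pi$.
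\end{proof}

\begin{lem}\label{NET}
There is a set $\mathcal N\subset X'$ with $\log\#\mathcal N\ll d^2\log d$ and the following property. For every $L\in X'$ there is $L_0\in\mathcal N$ such that each $x\in P(L_0)$ lies within distance $d^{-3/2}$ of $L$.
\end{lem}
\begin{proof}
For $L\in X'$ let $m$ be the dimension of the span of $P(L)$. Choose $y_1,\ldots,y_m\in P(L)$ spanning a parallelepiped of maximal $m$-volume. Then every $x\in P(L)$ is of the form $\sum b_ly_l$ with $|b_l|\leq1$. Put $\Gamma=\{b\in\R^m:\sum b_ly_l\in L\}\supset\Z^m$. The index $[\Gamma:\Z^m]$ is at most the number of points of $L$ of length at most $dR$. By a packing argument this is at most $q_0=(21d)^d$. The Hermite normal form of $\Gamma^*\subset\Z^m$ shows that there are at most $q_0^{2d}$ possibilities for $\Gamma$.

Classify the lattices by $m$, $\Gamma$ and the integer parts of the coordinates of $d^3y_1,\ldots,d^3y_m$. There are $e^{O(d^2\log d)}$ classes; let $\mathcal N$ contain one lattice from each. If $L_0$ and $L$ are in the same class, with chosen vectors $y_l$ and $y_l'$, then $|y_l-y_l'|\leq d^{-5/2}$. So $x=\sum b_ly_l\in P(L_0)$ is within $d^{-3/2}$ of $\sum b_ly_l'\in L$.
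\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{MH}]
Let $dw$ be the uniform probability measure on the unit sphere, and let $\beta$ be the measure of a cap of angular radius $\delta$. Put $\kappa=2^{-d}Cd^2\log d$, with $C$ a large absolute constant. Consider a Poisson process of pairs $(w,t)$, with $|w|=1$ and $t>0$, of finite intensity $\kappa\beta^{-1}|\rho'(t)|\,dw\,dt$. To each pair attach the closed cone of all $x$ which have length at most $(1+\frac1d)t$ and angle at most $(1+\frac1d)\delta$ with $w$. This cone has volume at most $e^2\beta v_dt^d$. So the expected total volume of the cones is at most
\begin{align*}
e^2\kappa\int_0^\infty v_dt^d|\rho'(t)|\,dt=e^2\kappa\int_{\R^d}\rho(|x|)\,dx=e^2Cd^2\log d.
\end{align*}

Say that $(w,t)$ \emph{captures} $x$ if $t\geq|x|$ and the angle between $w$ and $x$ is at most $\delta$. The pairs capturing $x$ form a set of intensity $\kappa\rho(|x|)$. For $x\in P(L_0)$ these sets are disjoint, by Lemma \ref{MASS}. By the same lemma, the probability that no point of $P(L_0)$ is captured is at most $\exp(-\frac14Cd^2\log d)$. Hence, if $C$ is large, there is a realization in which the cones have total volume at most $2e^2Cd^2\log d$, and some point of $P(L_0)$ is captured for every $L_0\in\mathcal N$.

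If $(w,t)$ captures $x$ and $|x|>r$, then every point within distance $d^{-3/2}\leq5d^{-2}|x|$ of $x$ is non-zero and lies in the cone attached to $(w,t)$. By Lemma \ref{NET}, every $L\in X'$ therefore has a non-zero point in one of the cones. The union of the cones, their negatives and the ball of radius $r$ has volume $O(d^2\log d)$, and has no admissible lattice in $X_1$. Its radial function is even, positive, bounded and upper semicontinuous, hence a decreasing limit of even continuous functions. So this union is contained in a bounded symmetric star body of volume $O(d^2\log d)$.
\end{proof}

\end{document}
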